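# One curve over $\mathbf F_p$ for all finite groups of Lie type in characteristic $p$

Claude

*Autonomous unpublished manuscript*

**Abstract.** Luo and Xu constructed a curve over $\mathbf F_p$ that has a geometrically connected étale $\mathrm{SL}_2(\mathbf F_{p^r})$-cover for every $r\ge4$. We construct a single curve over $\mathbf F_p$ that has such a cover for every quasisimple group of Lie type in characteristic $p$, of any type and rank and over any field. More precisely, a product of such groups is an unramified regular Galois group over some curve over $\mathbf F_p$ if and only if it is topologically finitely generated. We also show that the Moon–Taguchi finiteness conjecture fails over every global function field of characteristic $p$, in every dimension $n\ge2$.

## 1. Introduction

Fix a prime $p$ and put $k=\mathbf F_p$. The letter $q$ denotes a power of $p$. A *curve* is smooth, projective and geometrically connected over $k$. A Galois representation of a global function field is *geometric* if the extension it cuts out is *regular*, that is, has no new constants.

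### Known results

Moon and Taguchi [MT] conjectured that a global function field $K$ has only finitely many semisimple geometric representations $G_K\to\mathrm{GL}_n(\bar k)$ with bounded Artin conductor. They proved this for solvable image. Luo [Lu] proved it when $\operatorname{char}K\ne p$, provided that $p$ is odd or $n=2$.

Frey, Kani and Völklein [FKV] constructed unramified regular extensions whose groups are infinite products of groups $\mathrm{PSL}_n(\mathbf F_{p_i})$, with varying primes $p_i$. Moon and Taguchi asked whether powers of one prime could be used instead.

The best previous result known to us is that of Luo and Xu [LX]. Using $D$-elliptic sheaves, they construct infinitely many curves whose fundamental group has a geometric quotient $\mathrm{SL}_2(\mathbf F_{p^r})$ for every $r\ge4$. They thereby realize $\prod_{r\ge4}\mathrm{PSL}_2(\mathbf F_{p^r})$. They expect an analogue for each fixed rank $n$, and leave it open.

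Earlier, Laszlo [La] and Yang [Ya] found rank-two representations over $\mathbf F_{2^e}[[s]]$ with infinite geometric image, on curves of genus two in characteristic two. These answer a question of de Jong.

### New results

Let $\mathbf G$ be a simple simply connected group over $\bar k$ and $\sigma$ a Steinberg endomorphism. With eight small exceptions, $\mathbf G^\sigma$ is quasisimple [MaT, Thm. 24.17]. Let $\mathcal L_p$ consist of these quasisimple groups and their quotients by central subgroups. It includes the twisted groups and the Suzuki and Ree groups.

For a curve $X$ and $x\in X(k)$, let $\Pi(X,x)$ be the quotient of $\pi_1(X)$ by the closed normal subgroup generated by Frobenius at $x$. The group $\pi_1(X_{\bar k})$ surjects onto it. Its quotients are thus Galois groups of everywhere unramified regular extensions of $k(X)$ in which $x$ splits completely.

**Theorem A.** For every $p$ and $d\ge2$ there is a curve $X$ over $\mathbf F_p$, with a rational point $x$, such that all of the following are quotients of $\Pi(X,x)$:

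1. every product $\prod_{i\in I}G_i$ with $G_i\in\mathcal L_p$, repetitions allowed, that is topologically generated by $d$ elements;
2. $\mathrm{SL}_n(\mathbf F_q)$, for all $n\ge2$ and all $q$;
3. $\mathrm{SL}_n(R)$, for all $n\ge3$ and every commutative profinite $k$-algebra $R$ topologically generated by $d$ elements, for example $R=\mathbf F_p[[s_1,\dots,s_d]]$.

There are such curves of arbitrarily large genus.

**Corollary B.**

1. A product of groups in $\mathcal L_p$ is the Galois group of an everywhere unramified regular extension of $k(X)$, for some curve $X$, if and only if it is topologically finitely generated.
2. The product of all the simple groups in $\mathcal L_p$, each taken once, occurs in this way. So does its quotient $\prod\mathrm{PSL}_n(\mathbf F_q)$, taken over all $n\ge2$ and all $q$ with $(n,q)\ne(2,2),(2,3)$.

This answers the question of Moon and Taguchi in every rank and proves the expectation of [LX], with a curve that does not even depend on the rank. If ramification is allowed, the method applies to every base field of characteristic $p$.

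**Theorem C.** Let $K$ be any global function field of characteristic $p$, and let $n\ge2$. There is a divisor $\mathfrak N$ such that, for all large $q$, there is a geometric surjection $G_K\to\mathrm{SL}_n(\mathbf F_q)$ with Artin conductor at most $\mathfrak N$.

Thus in equal characteristic the Moon–Taguchi conjecture holds for the pair $(K,n)$ exactly when $n=1$.

### Method

We use explicit Lang equations $y=g\,F(y)$ in place of moduli spaces. The model case is
$$g=\begin{pmatrix}1&t^a\alpha\\0&1\end{pmatrix}\begin{pmatrix}1&0\\t^{-b}\beta&1\end{pmatrix},\qquad 0<a<b<pa,$$
where $\alpha,\beta$ are matrices of any size. At $t=\infty$ the zero of the second factor outweighs the pole of the first. At $t=0$ we move the first factor to the right, which applies Frobenius to it, and its zero then outweighs the pole of the second. We show that in such situations one finite extension removes the ramification for all $\alpha,\beta$ at once.

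Several ingredients are borrowed. Lang torsors were used to realize Galois groups by Nori [No]. The iteration in Lemma 3.1 is of the kind used for Hodge–Newton decompositions, as in [GHKR]. Producing monodromy from loops of rational curves is in the spirit of Harbater's mock covers and of Kollár [Ko]. Avoiding a locus of codimension two by hypersurface sections follows Serre [Se]. The use of a large Levi subgroup of type $A$ is as in Nikolov [Ni].

## 2. Graded groups and Lang torsors

Let $H$ be a smooth connected affine $k$-group with Frobenius endomorphism $F$. Let $c\mapsto\lambda_c$ be an action of $\mathbf G_m$ on $H$ by automorphisms. Let $M$ be the fixed subgroup, and put
$$U^\pm=\{h:\lim_{c\to0}\lambda_c^{\pm1}(h)=1\},\qquad P=MU^+.$$
We use the following facts from [CGP, §2.1, especially Prop. 2.1.8], applied to $H\rtimes\mathbf G_m$. These are smooth closed subgroups. The groups $U^\pm$ are connected and normalized by $M$, and their Lie algebras are the sums of the positive, respectively negative, weight spaces. Multiplication $U^-\times M\times U^+\to H$ is an open immersion.

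For $u\in U^\pm$ write $c\cdot u=\lambda_c^{\pm1}(u)$. This action extends to $c=0$, with $0\cdot u=1$. It makes $k[U^\pm]$ a graded Hopf algebra with degree-zero part $k$, where $f$ has degree $n$ if $f(c\cdot u)=c^nf(u)$. For $f$ of degree $n\ge1$,
$$f(uu')=f(u)+f(u')+\sum f'(u)f''(u'),\tag{2.1}$$
where $f',f''$ are homogeneous of positive degrees with sum $n$.

**Definition 2.1.** A *graded group of depth $\le w$* is a triple $(H,\lambda,\Phi)$, with $\Phi$ a $k$-endomorphism of $H$, satisfying the following conditions.

* **(G1)** The weights of $\lambda$ on $\operatorname{Lie}H$ lie in $[-w,w]$.
* **(G2)** $\Phi$ preserves $M$ and $U^\pm$. For $f\in k[U^\pm]$ of degree $n\ge1$ we have $f\circ\Phi=\sum_{n<j\le pn}f_j$, with $f_j$ of degree $j$.
* **(G3)** $H=H_1\times H_2$, compatibly with $\lambda$ and $\Phi$, where $\Phi=F$ on $H_1$ and $\Phi^2=F$ on $H_2$.

If $\Phi=F$, then (G2) and (G3) are automatic. The factor $H_2$ is needed only for Suzuki and Ree groups. A finite product of graded groups of depth $\le w$ is again one. By (G1) and the graded Nakayama lemma, $k[U^\pm]$ is generated in degrees $\le w$.

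Put $\Gamma=H^\Phi\subset H(k)$ and $\Gamma^\pm=\Gamma\cap U^\pm$. By the Lang–Steinberg theorem, $y\mapsto y\Phi(y)^{-1}$ is a finite étale right torsor $H\to H$ under the constant group $\Gamma$. The same holds for $U^\pm$ and $\Gamma^\pm$. So for a $k$-scheme $V$ and $g\in H(V)$ we obtain a $\Gamma$-torsor over $V$,
$$\mathcal T_g=\{y:y=g\,\Phi(y)\}.$$
Replacing $g$ by a *$\Phi$-conjugate* $h^{-1}g\Phi(h)$, with $h\in H(V)$, gives an isomorphic torsor.

Sections 3 and 4 prove the following.

**Theorem 2.2.** Given $p$ and $w,m\ge1$, there are a curve $X$ and $x\in X(k)$ with the following property. Let $(H,\lambda,\Phi)$ be any graded group of depth $\le w$ for which $\Gamma$ is generated by $m$ elements of $\Gamma^+$ and $m$ elements of $\Gamma^-$. Then $\Gamma$ is a quotient of $\Pi(X,x)$.

The dimension of $H$ is not bounded in this statement.

## 3. Uniform local splitting

Let $L$ be a complete discretely valued field of characteristic $p$, with valuation $\nu$, maximal ideal $\mathfrak m_L$ and arbitrary residue field. Put $\wp(y)=y^p-y$. By Hensel's lemma, $\wp$ is bijective on $\mathfrak m_L^j$ for $j\ge1$.

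Call a subset of $L$ *precompact* if it has finite image in every $L/\mathfrak m_L^j$. Such sets are bounded. They are stable under finite unions, products and additive spans, and they remain precompact in finite extensions of $L$. The preimage in $L$ of a precompact set under $\wp$ is precompact, because $\wp$ has kernel $k$ on $L/\mathfrak m_L^j$ for $j\ge1$.

Choose finitely many elements $\epsilon_i\in\mathfrak m_L$. Let $A\subset L$ be the ring of all power series in the $\epsilon_i$ with coefficients in $k$. It is a precompact, complete noetherian local ring. Let $\mathfrak a$ be its maximal ideal.

For an ideal $I\subset\mathfrak a$ write $H(I)=\ker(H(A)\to H(A/I))$, and similarly for subgroups of $H$. Since $A$ is local, the open immersion above gives
$$H(I)=U^-(I)\,M(I)\,U^+(I).\tag{3.1}$$

**Lemma 3.1.** Let $0\ne c\in\mathfrak a$. There is a finite separable extension $L'/L$, depending only on $L,A,c,w$, with the following property. For every graded group of depth $\le w$ and every $g\in H(L)$ such that $\lambda_c(g)$ or $\lambda_c^{-1}(g)$ lies in $H(\mathfrak a)$, the torsor $\mathcal T_g$ is trivial over $L'$.

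*Proof.* Definition 2.1 is symmetric under inverting $\lambda$, so assume $g_1=\lambda_c(g)\in H(\mathfrak a)$. Put $\Psi=\lambda_c\Phi\lambda_c^{-1}$. Then $\Phi$-conjugacy of $g$ corresponds to $\Psi$-conjugacy of $g_1$.

*Step 1: removing $U^-$.* For $v\in U^-(L)$ and $f\in k[U^-]$ of degree $n\ge1$, condition (G2) gives
$$f(\Psi v)=\sum_{j>n}c^{j-n}f_j(v).$$
Hence $\Psi(U^-(\mathfrak a^i))\subset U^-(\mathfrak a^{i+1})$.

Suppose $g_i=v_ib_i$ with $v_i\in U^-(\mathfrak a^i)$ and $b_i\in P(\mathfrak a)$. This holds for $i=1$ by (3.1). Put
$$g_{i+1}=v_i^{-1}g_i\Psi(v_i)=\bigl(b_i\Psi(v_i)b_i^{-1}\bigr)b_i.$$
The factor in parentheses lies in $H(\mathfrak a^{i+1})$. By (3.1), $g_{i+1}=v_{i+1}b_{i+1}$ with $v_{i+1}\in U^-(\mathfrak a^{i+1})$ and $b_{i+1}\equiv b_i\pmod{\mathfrak a^{i+1}}$. The product $h=v_1v_2\cdots$ converges, and
$$h^{-1}g_1\Psi(h)=\lim b_i=\mu u_0,\qquad \mu\in M(\mathfrak a),\quad u_0\in U^+(\mathfrak a).$$

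*Step 2: removing $M$.* On $M$ we have $\Psi=\Phi$. By (G3), $\Phi^{2j}(\mu)$ and $\Phi^{2j+1}(\mu)$ lie in $M(\mathfrak a^{p^j})$. So $h'=\mu\Phi(\mu)\Phi^2(\mu)\cdots$ converges, and $h'=\mu\Phi(h')$. Therefore
$$h'^{-1}\mu u_0\Psi(h')=\Phi(h')^{-1}u_0\Phi(h')\in U^+(\mathfrak a).$$
Thus $g$ is $\Phi$-conjugate over $L$ to some $u\in U^+(L)$ with $c\cdot u\in U^+(A)$.

*Step 3: splitting $\mathcal T_u$.* Choose $y\in U^+(L^{\rm sep})$ with $y=u\Phi(y)$. Then $F(y)=ey$, where $e=u^{-1}$ on $H_1$ and $e=(u\Phi(u))^{-1}$ on $H_2$. The upper bound in (G2) gives $c^p\cdot e\in U^+(A)$. For $f$ of degree $n\ge1$, formula (2.1) gives
$$\wp(f(y))=f(e)+\sum f'(e)f''(y),\tag{3.2}$$
where $f(e),f'(e)\in c^{-pn}A$ and $\deg f''<n$.

Set $L_0=L$ and $B_0=\{1\}$. Inductively, let $C_n$ be the additive span of $c^{-pn}AB_{n-1}$. Taking preimages in $L^{\rm sep}$, put
$$L_n=L_{n-1}(\wp^{-1}C_n),\qquad B_n=B_{n-1}\cup\wp^{-1}C_n.$$
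If $B_{n-1}\subset L_{n-1}$ is precompact, then so is $C_n$. In particular $C_n$ is finite modulo $\mathfrak m_{L_{n-1}}\subset\wp(L_{n-1})$. Hence $L_n/L_{n-1}$ is finite separable, and $B_n\subset L_n$ is precompact.

These fields depend only on $L,A,c$. By (3.2) and induction, $f(y)\in B_n$ for every $f$ of degree $n\ge1$. Since $k[U^+]$ is generated in degrees $\le w$, the point $y$ is defined over $L'=L_w$. ∎

Say that a morphism $u:\mathbf A^r\to U^\pm$ has *degree $\le D$* if the polynomial $f(u)$ has total degree $\le Dn$ for all $f$ of degree $n$. Such morphisms form a group, because $k[U^\pm]$ is a graded Hopf algebra.

From now on put
$$D=p+1,\qquad E=pD+1,\qquad a=4w.$$
For $k$-morphisms $u:\mathbf A^r\to U^+$ and $v:\mathbf A^r\to U^-$, define on $\mathbf A^r\times\mathbf G_m$
$$g_{u,v}(z,t)=\bigl(t^{a}\cdot u(z)\bigr)\bigl(t^{-a-2}\cdot v(z)\bigr).$$

**Proposition 3.2.** Let $z\in L^r$ and $t\in L^\times$ satisfy
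$$|\nu(t)|>pD\max\bigl(0,\max_i(-\nu(z_i))\bigr).\tag{3.3}$$
Then one finite separable extension of $L$ trivializes $\mathcal T_{g_{u,v}(z,t)}$ for all graded groups of depth $\le w$ and all $u,v$ of degree $\le D$.

*Proof.* Let $\tau\in\{t,t^{-1}\}$ have positive valuation. For the $\epsilon_i$, take the products of $\tau$ with the monomials in $z$ of degree $\le pD$, including $1$. They lie in $\mathfrak m_L$ by (3.3). For $n\ge1$ and any polynomial $Q$ over $k$ of degree $\le pDn$, we then have
$$\tau^nQ(z)\in\mathfrak a.\tag{3.4}$$
Write $u=u(z)$, $v=v(z)$ and $g=g_{u,v}(z,t)$. By (3.4), $\tau\cdot u$ and $\tau\cdot v$ lie in $H(\mathfrak a)$.

If $\tau=t^{-1}$, take $c=\tau^{a+1}$. Then $\lambda_c(g)=(\tau\cdot u)(\tau\cdot v)$, and Lemma 3.1 applies.

If $\tau=t$, replace $g$ by its $\Phi$-conjugate $g'=(t^{-a-2}\cdot v)\,\Phi(t^a\cdot u)$, and take $c=t^{a+3}$. Then
$$\lambda_c^{-1}(g')=(t\cdot v)\,u',\qquad u'=t^{-a-3}\cdot\Phi(t^a\cdot u).$$
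For $f$ of degree $n$ with $1\le n\le w$,
$$f(u')=\sum_{n<j\le pn}t^{aj-(a+3)n}f_j(u).$$
Each exponent is at least $a-3n\ge n$, and each $f_j(u)$ is a polynomial in $z$ of degree $\le pDn$. So $f(u')\in\mathfrak a$ by (3.4). These $f$ generate $k[U^+]$, so $u'\in U^+(\mathfrak a)$, and Lemma 3.1 applies again. ∎

## 4. Construction of the curve

**Lemma 4.1.** Suppose $\Gamma$ is generated by $\gamma_1,\dots,\gamma_m\in\Gamma^+$ and $\gamma_{m+1},\dots,\gamma_{2m}\in\Gamma^-$. Then there are $u:\mathbf A^{2m+1}\to U^+$ and $v:\mathbf A^{2m+1}\to U^-$ of degree $\le D$, with $u(0)=v(0)=1$, such that $\mathcal T_{uv}$ is geometrically connected.

*Proof.* In coordinates $z_0,\dots,z_{2m}$, put
$$\eta_i=z_i\cdot\bigl((z_0\cdot\gamma_i)\,\Phi(z_0\cdot\gamma_i)^{-1}\bigr),\qquad u=\eta_1\cdots\eta_m,\qquad v=\eta_{m+1}\cdots\eta_{2m}.$$
By (G2) these have degree $\le p+1$.

On the coordinate plane $(z_0,z_i)$ we have $uv=\eta_i$. This equals $1$ on the three lines $z_0=0$, $z_0=1$ and $z_i=0$. Over these lines every element of $\Gamma$ gives a constant section of $\mathcal T_{uv}$. Over the line $z_i=1$ there is the section $y=z_0\cdot\gamma_i$.

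These sections successively join the following points $(z_0,z_i;y)$:
$$(0,0;1),\quad(0,1;1),\quad(1,1;\gamma_i),\quad(1,0;\gamma_i),\quad(0,0;\gamma_i).$$
So the geometric component through $(0;1)$ is stable under every $\gamma_i$, and hence under $\Gamma$. It is therefore the whole torsor. ∎

**Lemma 4.2.** Let $B$ be a smooth projective geometrically connected $k$-variety, and let $o\in B(k)$. Take a nonempty finite set of prime divisors not containing $o$. Let $L_i$ be the corresponding completions of $k(B)$, and let $L_i'/L_i$ be finite separable extensions.

There is a finite separable surjection $Y\to B$ of degree $\ge2$, with $Y$ normal and geometrically integral, such that:

1. the completions of $k(Y)$ above $L_i$ contain $L_i'$;
2. there is exactly one point $o'$ above $o$, and it is smooth and $k$-rational;
3. every geometrically connected finite étale cover $T$ of an open neighbourhood of $o$ remains geometrically connected after pullback to $Y$.

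*Proof.* Enlarge the $L_i'$ by separable Eisenstein extensions so that they have a common degree $N\ge2$ over the $L_i$. Let $Q_i$ be the minimal polynomial of an integral primitive element of $L_i'/L_i$. Let $\mathfrak m$ be the maximal ideal of $\mathcal O=\mathcal O_{B,o}$, and choose $\pi\in\mathfrak m\setminus\mathfrak m^2$.

Apply the Chinese remainder theorem in the semilocal ring of $B$ at $o$ and at the generic points of the divisors. It gives a monic $Q(\xi)$ of degree $N$ that is as close as we wish to each $Q_i$ and satisfies $Q\equiv\xi^N-\pi\pmod{\mathfrak m^2}$. By Krasner's lemma we may assume $L_i[\xi]/(Q)\cong L_i'$. In particular $Q$ is separable and irreducible. Let $Y$ be the normalization of $B$ in $k(B)[\xi]/(Q)$. Then (1) holds.

The ring $\mathcal O[\xi]/(Q)$ is local with residue field $k$. It is regular, since $Q\notin(\mathfrak m,\xi)^2$. So it is the integral closure of $\mathcal O$ in $k(Y)$, which proves (2). A normal variety over a perfect field with a rational point is geometrically integral.

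For (3), work over $\bar k$. The pullback of $T$ is normal, and each of its components is finite and surjective over $T$. A point of $T$ above $o$ has just one preimage. So there is just one component. ∎

**Lemma 4.3.** Let $Y$ be a normal projective geometrically integral $k$-variety of dimension $n\ge2$. Let $Y^\circ$ be its smooth locus, and let $o'\in Y^\circ(k)$. There is a curve $X\subset Y^\circ$ through $o'$ over which every geometrically connected finite étale cover of $Y^\circ$ remains geometrically connected.

*Proof.* Poonen's Bertini theorem [Po, Thm. 1.2] provides smooth hypersurface sections over $k$ of a smooth quasiprojective scheme, subject to prescribed Taylor conditions at finitely many closed points. Apply it $n-1$ times, starting from $Y^\circ$. Each time, require the hypersurface to pass transversally through $o'$. Require it also to miss one chosen point on each irreducible component of what remains of $Y\setminus Y^\circ$. Since $\dim(Y\setminus Y^\circ)\le n-2$, the resulting section $X$ of $Y$ is smooth, projective, one-dimensional and contained in $Y^\circ$.

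Raise the equations to a common degree and apply a Veronese embedding. Then $X$ is set-theoretically $Y\cap\Lambda$, where $\Lambda\subset\mathbf P^N$ is linear of codimension $\le n-1$. Given a connected finite étale cover of $Y^\circ_{\bar k}$, let $Z$ be the normalization of $Y_{\bar k}$ in it.

The Fulton–Hansen theorem [FH] says that if a complete irreducible variety maps to $\mathbf P^N\times\mathbf P^N$ with image of dimension $>N$, then the preimage of the diagonal is connected. Applied to $Z\times\Lambda$, it shows that the preimage of $X$ in $Z$ is connected. Taking the trivial cover shows that $X$ is geometrically connected. ∎

**Proof of Theorem 2.2.** Let $B=\mathbf P^{2m+1}\times\mathbf P^1$, with affine coordinates $(z,s)$. Put
$$t=s(1+z_0)^E,\qquad o=(z=0,\ s=1).$$
Let $W$ be the complement of the four divisors
$$s=0,\qquad s=\infty,\qquad z_0=-1,\qquad (\text{hyperplane at infinity})\times\mathbf P^1.$$
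Along these divisors $\nu(t)$ equals $1,-1,E,-E$ respectively. The $z_i$ are integral along the first three and have simple poles along the last. So (3.3) holds in all four completions of $k(B)$.

Proposition 3.2 gives four local extensions. Apply Lemma 4.2 to them to get $(Y,o')$. Then apply Lemma 4.3 to get $X$, and put $x=o'$. These choices depend only on $p,w,m$.

Now take a graded group as in the theorem, and take $u,v$ from Lemma 4.1. The torsor $\mathcal T=\mathcal T_{g_{u,v}}$ on $\mathbf A^{2m+1}\times\mathbf G_m$ is geometrically connected, because its restriction to $t=1$ is. Being smooth, it is geometrically irreducible. The map $(z,t)$ identifies $W$ with an open subset of $\mathbf A^{2m+1}\times\mathbf G_m$. So $\mathcal T|_W$ is geometrically connected. Its fibre at $o$ is trivial, since $g_{u,v}(0,1)=1$.

By Lemma 4.2(3), the pullback of $\mathcal T|_W$ to $Y\times_BW$ is geometrically connected. It is unramified at every codimension-one point of $Y$: it is étale above $W$, and it is trivial over the completions above the four divisors. By purity of the branch locus [SGA1, X.3], it extends to a geometrically connected $\Gamma$-torsor on $Y^\circ$.

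By Lemma 4.3, the restriction of this torsor to $X$ is geometrically connected. Its fibre at $x$ is trivial. Its monodromy is therefore a surjection $\Pi(X,x)\to\Gamma$. ∎

## 5. Groups of Lie type as graded groups

We use the standard structure theory of finite groups of Lie type [St], [MaT], together with three further facts.

* **(F1)** Every nonabelian finite simple group is generated by two elements. They can be chosen to generate *invariably*, meaning that they still generate after each is replaced by any conjugate [KLS, Thm. 1.3]. Ordinary two-generation in Lie type is due to Steinberg. Invariable generation is used only in §7.
* **(F2)** A finite simple group of Lie type equals $UVUV$, where $U,V$ are opposite unipotent Sylow subgroups [GLMS]; see also [Sm].
* **(F3)** Finitely many surjections from a group onto nonabelian finite simple groups, with pairwise distinct kernels, are jointly surjective [Ha].

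Also, a subgroup of a perfect group that surjects onto the quotient by the centre is the whole group. So (F1) and (F2) give:

* **(F4)** A quasisimple $\mathbf G^\sigma$ is generated by eight elements taken from two given opposite unipotent Sylow subgroups.

**Lemma 5.1.** Let $n\ge6$ and $b=\lfloor n/2\rfloor$. Then $\mathrm{SL}_n(\mathbf F_q)$ is generated by at most $18$ matrices that are upper or lower block unitriangular for the partition $(b,n-b)$.

*Proof.* Index the first block by $i\in\mathbf Z/b$. Index the second by symbols $i'$, together with $*$ if $n$ is odd. On the first $2b$ coordinates put
$$u(\alpha)=\begin{pmatrix}1&\alpha\\0&1\end{pmatrix},\qquad v(\alpha)=\begin{pmatrix}1&0\\\alpha&1\end{pmatrix}.$$
For $\alpha\in\mathrm{GL}_b(\mathbf F_q)$ we have Whitehead's identity
$$h(\alpha):=\operatorname{diag}(\alpha,\alpha^{-1})=u(\alpha)v(-\alpha^{-1})u(\alpha)u(-1)v(1)u(-1).$$
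Let $\alpha_1$ be diagonal, with a generator of $\mathbf F_q^\times$ in position $0$ and $1$ elsewhere. Let $\alpha_2$ be the permutation $i\mapsto i+1$. As generators take the twelve factors of $h(\alpha_1)$ and $h(\alpha_2)$. Add the two elementary matrices with entry $1$ attached to each of the pairs $\{0,1'\}$, $\{0,2'\}$ and, if present, $\{0,*\}$.

Conjugating by powers of $h(\alpha_1)$ gives both full root groups for each of these pairs. Conjugating by powers of $h(\alpha_2)$ then gives them for all pairs $\{i,j'\}$ with $i+j\in\{1,2\}$. The pairs obtained form a connected graph on the index set. Commutators along paths give all root groups. ∎

**Proposition 5.2.** Let $\mathbf G^\sigma$ be quasisimple, with simple quotient $S$. Then $\mathbf G^\sigma$ is the group $\Gamma$ of a graded group of depth $\le29$ such that:

* $\Gamma$ is generated by at most $50$ elements of $\Gamma^+\cup\Gamma^-$;
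* $|S|\le|\Gamma^+|^{80}$.

*Proof.* Outside the Suzuki and Ree cases, $\mathbf G^\sigma=G(\mathbf F_q)$ for a quasi-split simply connected group $G$ over $\mathbf F_q$. Take $H=\operatorname{Res}_{\mathbf F_q/k}G$ and $\Phi=F$. A Frobenius-invariant assignment of integer weights to the set $\Delta$ of simple roots defines an $\mathbf F_q$-cocharacter of the adjoint torus, and hence an action $\lambda$ on $H$. Put $\ell=|\Delta|$.

*Case 1: $\ell\le10$.* Give every simple root weight $1$. The depth is the height of the highest root, which is at most $29$. The groups $\Gamma^\pm$ are opposite Sylow $p$-subgroups. Both assertions follow from (F2) and (F4).

*Case 2: $\ell\ge11$.* Now $G$ is classical. Use Bourbaki's numbering of $\Delta$.

* In type ${}^2A_\ell$, put $n=\lfloor(\ell+1)/2\rfloor$ and $q'=q^2$. Let $J$ consist of $\alpha_1,\dots,\alpha_{n-1}$ and their Frobenius images.
* In all other types, put $n=\ell-1$, $q'=q$ and $J=\{\alpha_1,\dots,\alpha_{n-1}\}$.

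Then $n\ge\max(6,\ell/2)$ and $|\Delta\setminus J|\le2$. The derived group of the Levi subgroup attached to $J$ has group of rational points $\mathrm{SL}_n(\mathbf F_{q'})$.

Put $b=\lfloor n/2\rfloor$. Give weight $1$ to $\Delta\setminus J$ and to the Frobenius orbit of $\alpha_b$, and weight $0$ to the other simple roots. At most four simple roots have weight $1$, and the highest root has coefficients at most $2$. So the depth is at most $8$. The $18$ generators of $\mathrm{SL}_n(\mathbf F_{q'})$ from Lemma 5.1 lie in $\Gamma^+\cup\Gamma^-$.

The group $\Gamma$ is generated by the positive and negative root subgroups $X_O^\pm$ attached to the Frobenius orbits $O\subset\Delta$. For $O\subset J$ these lie in $\mathrm{SL}_n(\mathbf F_{q'})$. For each of the at most two other orbits, $X_O^\pm\subset\Gamma^\pm$ are opposite Sylow $p$-subgroups of $\mathrm{SL}_2(q)$, $\mathrm{SL}_2(q^2)$ or $\mathrm{SU}_3(q)$.

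If that group is quasisimple, eight elements of $X_O^+\cup X_O^-$ generate it, by (F4). Otherwise it is $\mathrm{SL}_2(2)$, $\mathrm{SL}_2(3)$ or $\mathrm{SU}_3(2)$. Then $|X_O^\pm|\le8$, and we take all elements of $X_O^\pm$. So $18+2\cdot16=50$ generators suffice.

There are at most $\ell^2$ positive roots, so (F2) gives $|S|\le q^{4\ell^2}$. On the other hand
$$|\Gamma^+|\ge q^{b(n-b)}\ge q^{n^2/5}\ge q^{\ell^2/20}.$$

*Case 3: Suzuki and Ree groups.* Let $G$ be split and simply connected over $k$, of type $B_2$ or $F_4$ with $p=2$, or of type $G_2$ with $p=3$. Its special isogeny $\varphi$ is defined over $k$ and satisfies
$$\varphi^2=F,\qquad\varphi(x_\alpha(\xi))=x_{\bar\alpha}(\pm\xi^{e(\alpha)}).$$
Here $\alpha\mapsto\bar\alpha$ preserves $\Delta$ and positivity, and exchanges long and short roots. The exponent $e(\alpha)$ is $1$ for long $\alpha$ and $p$ for short $\alpha$. The group in question is $G(\mathbf F_q)^{\varphi^{r}}$, where $q=p^r$ and $r=2j+1$.

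Let $H=\operatorname{Res}_{\mathbf F_q/k}G_{\mathbf F_q}$, so that $H(R)=G(R\otimes\mathbf F_q)$. The Frobenius of $\mathbf F_q$ induces an automorphism $\theta$ of $H$ of order $r$. It commutes with the endomorphism induced by $\varphi$, and on $H$ we have $\varphi^2=F_H\theta$.

Put $\Phi=\varphi\theta^j$. Then $\Phi^2=F_H\theta^r=F_H$. On $H(k)=G(\mathbf F_q)$ we have $\theta=\varphi^2$, so $\Phi=\varphi^r$ there. Thus $H^\Phi$ is the required group.

Let $\lambda$ have weight $2$ on short simple roots and $3$ on long simple roots. The depth is at most $27$, and $\Phi$ preserves $M$ and $U^\pm$. Checking on the root groups of $\pm\Delta$ gives $\Phi\lambda_c=\lambda'_c\Phi$, where $\lambda'$ has weight $3$ on short simple roots and $2p$ on long ones. So
$$\langle\chi,\lambda\rangle<\langle\chi,\lambda'\rangle\le p\langle\chi,\lambda\rangle$$
for every simple root $\chi$, and hence for every nonempty sum $\chi$ of simple roots. Decomposing $k[U^\pm]$ into eigenspaces for the split adjoint torus proves (G2).

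The groups $\Gamma^\pm$ are opposite Sylow $p$-subgroups, and we conclude as in Case 1. ∎

## 6. Proofs of Theorem A and Corollary B

Take $(X,x)$ from Theorem 2.2 with $w=29$ and $m=50+80d$, and write $\Pi=\Pi(X,x)$.

The fundamental group of a curve is topologically finitely generated [SGA1, X.2]. So $\Pi$ has only finitely many continuous homomorphisms to any finite group. By compactness, an inverse limit of finite quotients of $\Pi$ along surjective maps is again a quotient of $\Pi$. We may therefore assume that $I$ and $R$ in Theorem A are finite.

**Part (1).** Let $I=\{1,\dots,N\}$. Write $G_i$ as a central quotient of a group $\Gamma_i$ from Proposition 5.2, and let $S_i$ be its simple quotient. The centre of $\Gamma_i$ has order prime to $p$, so $\Gamma_i^+$ injects into $S_i$. Since $\prod S_i$ has $d$ generators, each isomorphism type $S$ occurs at most $|S|^d$ times among the $S_i$.

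For each $i$ choose a generating tuple of $\Gamma_i$ consisting of $50$ elements of $\Gamma_i^+$ followed by $50$ elements of $\Gamma_i^-$, padding with $1$'s. We now append $80d$ further elements of $\Gamma_i^+$, successively for $i=1,\dots,N$. We require that, for $j<i$, no isomorphism $S_j\to S_i$ carries the $j$-th extended tuple to the $i$-th.

For each $j<i$, at most one isomorphism $S_j\to S_i$ matches the first $100$ entries, because they generate. So fewer than $|S_i|^d$ choices are forbidden. There are $|\Gamma_i^+|^{80d}\ge|S_i|^d$ choices, so the requirement can be met.

The extended tuples define surjections from a free group onto the $S_i$, with pairwise distinct kernels. By (F3) they jointly generate $\prod S_i$. Hence they generate its perfect central extension $\Gamma=\prod\Gamma_i$.

Thus $\Gamma$ is generated by at most $m$ elements of $\prod\Gamma_i^+$ and $m$ elements of $\prod\Gamma_i^-$. Apply Theorem 2.2 to the product of the graded groups. It shows that $\Gamma$, and hence $\prod G_i$, is a quotient of $\Pi$.

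**Part (2).** This follows from (1) and (F1), except for $\mathrm{SL}_2(\mathbf F_2)$ and $\mathrm{SL}_2(\mathbf F_3)$. Each of these is generated by two elementary matrices, so Theorem 2.2 applies directly.

**Part (3).** Take $H=\operatorname{Res}_{R/k}\mathrm{SL}_n$ and $\Phi=F$. Over a commutative Artinian ring, $\mathrm{SL}_n$ is generated by the elementary matrices $e_{ij}(\cdot)$. In particular the smooth group $H$ is connected.

For $n\ge6$, let $\lambda$ be the block grading of Lemma 5.1. For $n\le5$, give every simple root weight $1$. In either case $\mathrm{SL}_n(k)$ is generated by at most $18$ elements of $\Gamma^+\cup\Gamma^-$. Add the elements $e_{1n}(r_1),\dots,e_{1n}(r_d)\in\Gamma^+$, where the $r_l$ generate $R$.

Consider the set of $r\in R$ such that every $e_{ij}(r)$ lies in the subgroup generated. It contains $1$. It contains the $r_l$, by conjugation with signed permutation matrices. It is a subring, because $[e_{ij}(r),e_{jl}(r')]=e_{il}(rr')$ for distinct $i,j,l$. So it is all of $R$, and Theorem 2.2 applies.

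**Large genus.** Since $\pi_1(X_{\bar k})$ is nonabelian, $X$ has genus at least $2$. Lemma 4.2 with $(B,o)=(X,x)$ gives a pointed curve that has all the same quotients. Its genus is larger, by Riemann–Hurwitz. Iterating completes the proof of Theorem A. ∎

**Proof of Corollary B.** In (1), sufficiency is Theorem A(1), and necessity is the finite generation of $\pi_1(X)$. For (2), facts (F1) and (F3) show that a product of pairwise nonisomorphic nonabelian finite simple groups is topologically generated by two elements. For fixed $p$, the listed groups $\mathrm{PSL}_n(\mathbf F_q)$ are simple and pairwise nonisomorphic. ∎

## 7. Proof of Theorem C

Let $q\ge4$, $H=\operatorname{Res}_{\mathbf F_q/k}\mathrm{SL}_n$ and $\Phi=F$. Give every simple root weight $1$, so that $w=n-1$. By (F1), choose $\gamma_0,\gamma_1\in\Gamma=\mathrm{SL}_n(\mathbf F_q)$ whose images invariably generate $\mathrm{PSL}_n(\mathbf F_q)$. Neither is scalar.

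By Lang's theorem, choose $y_i\in H(\bar k)$ with $F(y_i)=y_i\gamma_i$. The element $g_i=y_i\gamma_i^{-1}y_i^{-1}$ is fixed by $F$, so it is a nonscalar element of $\Gamma$. We have $y_i\in\mathcal T_{g_i}$. Hence the torsor $\mathcal T_{g_i}$ over $k$ has Frobenius class $\gamma_i$.

By Sourour's theorem [So, Thm. 1], a nonscalar matrix of determinant one over a field is similar to the product of an upper and a lower unitriangular matrix. Adjusting by a diagonal matrix, we may take the conjugating matrix in $\Gamma$. Such a conjugation does not change the torsor. So we may assume $g_i=u_iv_i$, with $u_i\in\Gamma^+$ and $v_i\in\Gamma^-$.

On the affine line with coordinate $s$, put
$$u(s)=((1-s)\cdot u_0)(s\cdot u_1),\qquad v(s)=((1-s)\cdot v_0)(s\cdot v_1),\qquad t=1+s^{E-1}(s-1).$$
Both $u$ and $v$ have degree $\le1$. The torsor of $g_{u,v}(s,t)$ defines a representation $\rho_q:G_{k(s)}\to\Gamma$. It is unramified outside the set $\Sigma$ of zeros and poles of $t$, which does not depend on $q$. Condition (3.3) holds at every place of $\Sigma$, with $z=s$. By Proposition 3.2, at each such place all the $\rho_q$ become trivial over one finite separable extension of the completion.

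At $s=0$ and $s=1$, the element $g_{u,v}(s,t)$ equals $g_0$ and $g_1$ respectively. So the image of $\rho_q$ contains conjugates of $\gamma_0$ and $\gamma_1$, and therefore equals $\Gamma$. The geometric image is normal in $\Gamma$ with cyclic quotient. Since $\Gamma$ is perfect, the geometric image also equals $\Gamma$.

Now write $K$ as a separable extension of $k(s)$, of degree $e$. The geometric image of $\rho_q|_{G_K}$ has index at most $e$ in $\Gamma$. A proper subgroup of index at most $e$ would force $|\mathrm{PSL}_n(\mathbf F_q)|\le e!$. So for large $q$ the restriction $\rho_q|_{G_K}$ is surjective and geometric.

These restrictions are unramified outside the places above $\Sigma$. At each place above $\Sigma$ they factor through a fixed finite Galois group, with ramification groups $G_0\supset G_1\supset\cdots$. For $V=\bar k^{\,n}$, the conductor exponent
$$\sum_{i\ge0}\frac{\operatorname{codim}V^{G_i}}{[G_0:G_i]}$$
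is therefore bounded independently of $q$. ∎
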